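\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Hypergraphs attain all possible algebraic densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all sufficiently large $k$, every algebraic number in $[k!/k^k,1)$ is the Tur\'an density of a single $k$-uniform hypergraph. This range is best possible. We also show that the accumulation point of Tur\'an densities found by Conlon and Sch\"ulke equals $1-(\log k-\log\log k+\gamma+o(1))/k$, where $\gamma$ is Euler's constant.
\end{abstract}

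\maketitle

\section{Introduction}

A $k$-graph is a hypergraph all of whose edges have $k$ vertices. For a $k$-graph $F$, write $\mathrm{ex}(n,F)$ for the largest number of edges in an $F$-free $k$-graph on $n$ vertices and
\[
\pi(F)=\lim_{n\to\infty}\mathrm{ex}(n,F)\Big/\binom nk
\]
for the Tur\'an density of $F$. We study the set $\Pi^{(k)}=\{\pi(F):F\text{ is a $k$-graph}\}$.

The Erd\H os--Stone--Simonovits theorem gives $\Pi^{(2)}=\{0,1/2,2/3,\dots\}$. For general $k$, a theorem of Erd\H os~\cite{E} implies that
\begin{equation}\label{eq:erdos}
\Pi^{(k)}\subseteq\{0\}\cup[k!/k^k,1).
\end{equation}
Conlon and Sch\"ulke~\cite{CS1} showed that $\Pi^{(k)}$, unlike $\Pi^{(2)}$, has an accumulation point below $1$ when $k\ge3$. They used the \emph{ladder} $L^{(k)}_\ell$, which consists of disjoint $(k-1)$-sets $S_1,\dots,S_\ell$ and one more vertex $t$, with the edges $S_i\cup\{v\}$ for $i<\ell$ and $v\in S_{i+1}$ and the edge $S_\ell\cup\{t\}$. Their main theorem says that $\pi(L^{(k)}_\ell)$ increases strictly to a limit $\alpha^{(k)}$, that $\Pi^{(k)}$ meets $[\alpha^{(k)},\alpha^{(k)}+\varepsilon]$ for every $\varepsilon>0$, and that $\alpha^{(k)}\le\frac{k-2}{k-1}$, with equality for $k=3$. They later found infinitely many accumulation points~\cite{CS2}, and Ai, Ding, Liu and Yang~\cite{ADLY} gave a general way of producing new accumulation points from old ones.

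Stronger results are available when a whole family may be forbidden. Following work of Frankl and R\"odl~\cite{FR84} and Pikhurko~\cite{P}, Liu and Pikhurko~\cite{LP} proved that the densities of possibly infinite families of $k$-graphs include an interval $[1-\delta_k,1]$. Gillott and Randall Shaw~\cite{GS} obtained the interval $[\frac92k!/k^k,c]$ for large $k$, where $c>0$ is an absolute constant. Li and Liu~\cite{LL} showed how to pass from certain finite families to a single hypergraph, with an explicit change in the density.

We show that for large $k$ the only restriction on the algebraic members of $\Pi^{(k)}$ is~\eqref{eq:erdos}.

\begin{theorem}\label{thm:short}
For all sufficiently large $k$, every algebraic number in $[k!/k^k,1)$ belongs to $\Pi^{(k)}$.
\end{theorem}

Thus every algebraic $\alpha\in(k!/k^k,1)$ is a limit of Tur\'an densities from both sides and is itself a Tur\'an density. It also follows that the accumulation points of $\Pi^{(k)}$ form the interval $[k!/k^k,1]$ and that $\Pi^{(k)}$ has subsets of every countable order type, which was conjectured in~\cite{CS2} for all $k\ge3$. Some lower bound on $k$ is needed in Theorem~\ref{thm:short}, since the jumps found by Baber and Talbot~\cite{BT} give a gap in $\Pi^{(3)}$ above $2/9$.

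In fact, each of these densities is attained by the blow-ups of one finite $k$-graph. Let $\lambda(H)$ denote the largest limiting edge density of blow-ups of $H$.

\begin{theorem}\label{thm:main}
There is an integer $k_0$ such that, for every $k\ge k_0$ and every algebraic $\alpha\in[k!/k^k,1)$, there are $k$-graphs $F$ and $H$ with the following properties:
\begin{enumerate}
\item No blow-up of $H$ contains $F$.
\item $\pi(F)=\lambda(H)=\alpha$.
\end{enumerate}
\end{theorem}

Conlon and Sch\"ulke~\cite{CS1} asked for the value of $\alpha^{(k)}$ when $k\ge4$. Our second result answers this up to $o(1/k)$ and shows that their bound is not tight for large $k$. Logarithms are natural and $\gamma=0.5772\ldots$ is Euler's constant.

\begin{theorem}\label{thm:ladder}
As $k\to\infty$,
\[
\alpha^{(k)}=1-\frac{\log k-\log\log k+\gamma+o(1)}{k}.
\]
\end{theorem}

The constant $k_0$ given by our proof is very large, and we do not know its least possible value. We also do not determine $\alpha^{(k)}$ exactly for any $k\ge4$ or decide whether it lies in $\Pi^{(k)}$.

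\section{Preliminaries}

A \emph{face} of a hypergraph is a subset of an edge. We write $G\to H$ if there is a homomorphism from $G$ to $H$, or equivalently if $G$ is contained in a blow-up of $H$. For a $k$-graph $G$, put
\[
p_G(x)=\sum_{e\in E(G)}\prod_{v\in e}x_v,\qquad
\Lambda(G)=\max\Big\{p_G(x):x\ge0,\ \sum_vx_v=k\Big\}.
\]
A single edge has $\Lambda=1$. We have $\lambda(G)=k!\Lambda(G)/k^k$, and this is also the largest probability that $k$ independent samples from a distribution on $V(G)$ form an edge.

The \emph{join} $G*H$ of two vertex-disjoint uniform hypergraphs has as edges all unions of an edge of $G$ and an edge of $H$. The \emph{product} $G_1\times\dots\times G_M$ of $k$-graphs has vertex set $\prod_iV(G_i)$, and its edges are the $k$-sets all of whose projections are edges. A set is a face of the product if each projection maps it injectively onto a face.

The following facts are standard (see~\cite{FR84,GS,K}). The third is the Lagrange condition and the last follows from supersaturation.

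\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $G\to H$, then $\Lambda(G)\le\Lambda(H)$.
\item If $G$ has an edge, then it has a subgraph with the same value of $\Lambda$ in which every pair of vertices is a face.
\item If $x$ attains $\Lambda(G)$, then the edges containing $v$ contribute $x_v\Lambda(G)$ to $p_G(x)$.
\item $\Lambda(G*H)=\Lambda(G)\Lambda(H)$.
\item If $F$ has an edge, then $\pi(F)=\sup\{\lambda(H):F\not\to H\}$.
\end{enumerate}
\end{lemma}

By the Tarski--Seidenberg theorem, a real number that is first-order definable in the ordered field $\mathbb R$ from algebraic parameters is algebraic. In particular, $\Lambda(G)$ is algebraic.

A \emph{witness} against a $k$-graph $H$ is a pair $(G,U)$, with $U\subseteq V(G)$, such that every pair in $U$ is a face of $G$ and there is no injective homomorphism from $G[U]$ to $H$. This implies $G\not\to H$. A finite list of witnesses $(G_i,U_i)$ is \emph{complete} if every $k$-graph $G$ with $\Lambda(G)>\Lambda(H)$ contains some $G_i$. As in~\cite{LL}, we merge such a list into one hypergraph by taking a product.

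\begin{lemma}\label{lem:product}
Every $k$-graph $H$ with an edge has a complete list of witnesses. If $F$ is the product of the $k$-graphs in such a list and $F\not\to H$, then $\pi(F)=\lambda(H)$.
\end{lemma}

\begin{proof}
Suppose $\Lambda(G)>\Lambda(H)$. By Lemma~\ref{lem:basic}, we may assume that all pairs are faces of $G$, and $G\not\to H$. Then $(G,U)$ is a witness whenever $U=V(G)$ or $|U|>|V(H)|$. Choose such a $U$ of bounded size and keep only $G[U]$ and one edge through each pair in $U$. Only finitely many witnesses arise in this way. For the second statement, $F$ maps to each of its factors, hence to every $G$ with $\lambda(G)>\lambda(H)$. Now apply Lemma~\ref{lem:basic}(5).
\end{proof}

A \emph{transversal} of an $r\times k$ matrix, where $r\le k$, is a choice of one entry from each row, in distinct columns. If $r<k$, one can pass between any two transversals by changing the choice in one row at a time. If $r=k$, one can do so by \emph{swaps}, which exchange the columns chosen in two rows.

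\begin{lemma}\label{lem:matrix}
If all transversals of a square $0/1$ matrix have the same sum, then either all rows are equal or every row is constant.
\end{lemma}

\begin{proof}
Swaps show that the difference of any two rows is a constant vector. If it is ever nonzero, then one row is zero, so every row is constant.
\end{proof}

Finally, give $[n]^M$ the uniform probability measure $\sigma$ and call two points adjacent if they differ in every coordinate. Independent sets have measure at most $1/n$. For $n\ge3$, equality holds only for the \emph{slices} $\{y:y_i=v\}$~\cite{GL}. The nontrivial normalised eigenvalues of this graph have absolute value at most $1/(n-1)$, so the expander mixing lemma gives
\begin{equation}\label{eq:mixing}
\sigma(A)\sigma(A')\le(n-1)^{-2}
\end{equation}
whenever no point of $A$ is adjacent to a point of $A'$. We need the following theorem of Ghandehari and Hatami~\cite{GH}, which sharpens a result of Alon, Dinur, Friedgut and Sudakov~\cite{ADFS}.

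\begin{theorem}\label{thm:GH}
Let $n\ge20$ and $0\le\varepsilon<10^{-9}$. If $I\subseteq[n]^M$ is independent and $\sigma(I)=(1-\varepsilon)/n$, then $\sigma(I\triangle J)\le40\varepsilon/n$ for some slice $J$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:main}}

Call an $r$-graph $D$ \emph{decodable} if for every $k>r$ there is a map $\mathrm{dec}\colon V(D)^k\to V(D)$ with the following property: whenever all transversals of an $r\times k$ matrix are edges of $D$, the images of its $r$ rows under $\mathrm{dec}$ form an edge of $D$.

\begin{proposition}\label{prop:D}
There is an integer $r\ge4$ such that, for every algebraic $\beta\in[1,2]$, some decodable $r$-graph $D$ has $\Lambda(D)=\beta$.
\end{proposition}

We prove this in Part I. We then use it to prove the theorem for $\alpha\le k^{-7}$ in Part II and for $\alpha\ge k^{-7}$ in Part III.

\subsection{Part I}
We shall simulate an edge with an arbitrary algebraic weight $\rho\in[0,1]$. The leading binary digits of $\rho$ will be built in directly, and the remainder will come from a small optimisation problem. In the first two lemmas, implied constants may depend on $\rho$.

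\begin{lemma}\label{lem:poly}
Let $\rho$ be a real algebraic number and $M$ a large integer. There is a polynomial $P$ of degree at most $4$ in $n=O(M)$ variables, with integer coefficients of size $M^{O(1)}$, whose maximum on $[-1,1]^n$ lies in $2^M\rho+\Z$.
\end{lemma}

\begin{proof}
Let $f\in\Z[x]$ be the minimal polynomial of $\rho$, of degree $d$. Write $2^M\rho=I+w^*$ with $I\in\Z$ and $|w^*|\le1/2$. For a positive integer $c$, put
\[
g(w)=2^{M-c}f\big(2^{-M}(I+w)\big)=\sum_{i=0}^da_iw^i.
\]
Then $g(w^*)=0$, and the coefficients of $g$ differ by $O(2^{-M})$ from those of $2^{-c}f'(\rho)(w-w^*)$. Fix $c=O(1)$ so that all $|a_i|\le1/2$. Since $f'(\rho)\ne0$, the derivative $g'$ is bounded away from zero on $[-1,1]$.

Let $J=c+dM$, so that $2^Ja_i\in\Z$. Set $a_{i0}=a_i$ and $a_{i,j+1}=2a_{ij}-c_{ij}$, where $c_{ij}$ is an integer nearest to $2a_{ij}$. Then $|a_{ij}|\le1/2$ and $a_{iJ}=0$. Take variables $y_{ij}$, for $0\le i\le d$ and $0\le j<J$, and $w_1,\dots,w_d$. With $y_{iJ}=0$ and $w_0=1$, consider the equations
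\[
2y_{ij}-y_{i,j+1}-c_{ij}=0,\qquad w_{i+1}-w_1w_i=0\quad(1\le i<d),\qquad\sum_{i=0}^dy_{i0}w_i=0.
\]
This is a quadratic system $R(v)=0$ with as many equations as variables. It has the solution $v^*$ given by $y_{ij}=a_{ij}$ and $w_i=(w^*)^i$. If $\|v\|_\infty\le1$ and $\|R(v)\|_\infty=\varepsilon$, the three groups of equations give in turn $|y_{ij}-a_{ij}|\le\varepsilon$, $w_i=w_1^i+O(\varepsilon)$ and $g(w_1)=O(\varepsilon)$. Hence
\begin{equation}\label{eq:cond}
\|v-v^*\|_\infty=O(\|R(v)\|_\infty).
\end{equation}
As $v^*$ is an interior point of the cube, the Jacobian $R'(v^*)$ is invertible and its inverse has entries $O(1)$.

Let $\mathcal L(v,u)=w_1+c'\,u\cdot R(v)$. For a suitable positive integer $c'=O(1)$, there is $u^*$ with $\|u^*\|_\infty\le1$ such that $\nabla\mathcal L$ vanishes at $z^*=(v^*,u^*)$. We have $\nabla_u\mathcal L=c'R(v)$ and
\[
c'R'(v^*)^{T}(u-u^*)=\nabla_v\mathcal L-c'\big(R'(v)-R'(v^*)\big)^{T}u.
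\]
Together with~\eqref{eq:cond}, these give $\|z-z^*\|_2\le M^{O(1)}\|\nabla\mathcal L(z)\|_2$ whenever $\|z\|_\infty\le1$. Taylor's theorem gives $|\mathcal L(z)-w^*|\le M^{O(1)}\|z-z^*\|_2^2$ on the same cube. So, for some integer $K=M^{O(1)}$, the polynomial $P=\mathcal L-K\|\nabla\mathcal L\|_2^2$ has maximum $w^*$.
\end{proof}

A \emph{block} is a finite set $V$ with a fixed partition $V^+\cup V^-$. A \emph{biclique} in $V$ is the complete bipartite graph between two disjoint, possibly empty, subsets $Y$ and $Y'$. Its \emph{weight} under a probability measure $\mu$ on $V$ is $4\mu(Y)\mu(Y')\le1$. The \emph{cut} of a function $g\colon V\to\{\pm1\}$ is the biclique between $g^{-1}(1)$ and $g^{-1}(-1)$, and has weight $1-(\E_\mu g)^2$. The \emph{sign cut} is the biclique between $V^+$ and $V^-$.

\begin{lemma}\label{lem:quad}
Let $\rho$ be a real algebraic number and $N$ a large integer. There are four blocks and a list of at most $2^N$ quadruples, each consisting of one biclique in each block, with the following property. Let $S(\mu_1,\dots,\mu_4)$ be the sum over the list of the products of the four weights. Then the maximum $S^*$ of $S$ lies in $2^{5N}\rho+\Z$ and is attained by measures giving every sign cut weight $1$.
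\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:poly} to $\rho/192$ and $M=5N$ to obtain $P$ and $n$. Each block is a copy of $\{\pm1\}^{\{0,\dots,n\}}$, partitioned according to the coordinate $v_0$. For $b\in[4]$ and $i\in[n]$, put $x_i^b=\E_{\mu_b}v_i$. Also put $x_0^b=1$ and
\[
s=\sum_{b=1}^4\Big((\E_{\mu_b}v_0)^2+\sum_{i=1}^n(\E_{\mu_b}v_0v_i)^2\Big).
\]
Sign cuts have weight $1+O(s)$. For $i\in[n]$ and $\epsilon=\pm1$, the two bicliques between $\{v_i=\epsilon,v_0=\tau\}$ and $\{v_0=-\tau\}$, where $\tau=\pm1$, have total weight
\[
1+\epsilon x_i^b-(\E v_0)(\E v_0+\epsilon\E v_0v_i)=1+\epsilon x_i^b+O(s).
\]
The same total is obtained for $i=0$ from zero or two sign cuts. We now use the identities
\begin{align*}
\sum_{\epsilon_1\epsilon_2\epsilon_3\epsilon_4=\pm1}\ \prod_{b=1}^4(1+\epsilon_bx^b_{i_b})&=8\pm8x^1_{i_1}x^2_{i_2}x^3_{i_3}x^4_{i_4},\\
\sum_{\epsilon}(1+\epsilon x_i^b)(1+\epsilon x_i^{b'})+\big(1-(x_i^b)^2\big)+\big(1-(x_i^{b'})^2\big)&=4-(x_i^b-x_i^{b'})^2.
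\end{align*}
Placing sign cuts in unused blocks, we can realise each right-hand side, up to $O(s)$, by boundedly many quadruples.

Let $\widetilde P(x^1,\dots,x^4)$ be the symmetric function which is affine in each argument and satisfies $\widetilde P(x,x,x,x)=P(x)$. Then $24\widetilde P$ has integer coefficients. In the expansion of $\widetilde P$ about the mean $\bar x$ of its arguments, the linear terms cancel by symmetry. So, for some integer $K_1=N^{O(1)}$,
\begin{equation}\label{eq:polar}
192\widetilde P(x^1,\dots,x^4)-K_1\sum_{b<b'}\|x^b-x^{b'}\|_2^2\le192P(\bar x).
\end{equation}
By the identities, $N^{O(1)}$ quadruples realise an integer plus the left-hand side of~\eqref{eq:polar}, with an error at most $K_2s$ for some integer $K_2=N^{O(1)}$.

Add $K_2$ copies of each of the $4(n+1)$ quadruples having the cut of $v_0$ or of some $v_0v_i$ in one block and sign cuts elsewhere. They contribute at most $K_2(4(n+1)-s)$, with equality if $s=0$. Thus $S\le I+192\max P$ for a fixed integer $I$. Equality holds when every $\mu_b$ is the product measure for which $\E v_0=0$ and $(\E v_i)_{i\in[n]}$ is a fixed maximiser of $P$. The list has $N^{O(1)}\le2^N$ members.
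\end{proof}

Now take ten disjoint blocks $V_0,\dots,V_9$. A \emph{test} is a $20$-graph of the following kind. Some blocks are said to be \emph{read}. For each choice $a$ of one vertex from $V_b^+$ in every read block, a biclique is prescribed in every other block. An edge consists of such a choice $a$, one vertex from $V_b^-$ in every read block, and one edge from each biclique prescribed for $a$. Unless we say otherwise, the prescribed biclique is the sign cut.

Given probability measures $\mu=(\mu_0,\dots,\mu_9)$ on the blocks, the \emph{value} of a test $A$ is $p_A(2\mu)$. For $a\in V_b^+$, put $\nu_b(a)=4\mu_b(a)\mu_b(V_b^-)$. Then $\nu_b$ has total mass at most $1$. The value of a test is the integral of the product of the prescribed weights with respect to the measures $\nu_b$ on the read blocks, so it is at most $1$.

\begin{lemma}\label{lem:tests}
There is an absolute constant $C\in\mathbb N$ such that, for every algebraic $\rho\in[0,1]$, there are tests $A_0,\dots,A_{30}$ on the same ten blocks whose values $\theta_0,\dots,\theta_{30}$ satisfy the following, where $\Delta=\sum_{j=1}^{30}(1-\theta_j)$.
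\begin{enumerate}
\item For some $\mu$, we have $\Delta=0$ and $\theta_0=\rho$.
\item For all $\mu$, we have $\theta_0\le\rho+C\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\rho\in\{0,1\}$, the empty test and the test consisting of sign cuts suffice. Otherwise, take $N$ large, let $V_6,\dots,V_9$ be the blocks from Lemma~\ref{lem:quad}, and let $m\le2^N$ be the number of quadruples. The integer $I=2^{5N}\rho-S^*$ satisfies $0\le I\le2^{5N}-m$, because $0\le S^*\le m$ and $0<\rho<1$. From now on, implied constants are absolute.

Let $V_0,\dots,V_5$ be copies of $\F_2^{\{0,\dots,N\}}$, with $V_b^+=\{v:v_0=0\}$ identified with $\F_2^N$. Write $\chi_y(v)=(-1)^{y\cdot v}$. For each $b\le5$, we form five tests. Three read nothing and prescribe the cut of $\chi_y$ in $V_b$, one for each nonzero $y$ supported on $\{0,1\}$. The other two, one for each $y_0\in\F_2$, read $a$ and $a'$ from two other blocks among $V_0,\dots,V_5$. If the first nonzero coordinate of $a$ is $a_{j-1}$, with $2\le j\le N$, they prescribe in $V_b$ the cut of $\chi_y$ for
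\[
y=(y_0,a'_1,\dots,a'_{j-1},1,0,\dots,0).
\]
These are the tests $A_1,\dots,A_{30}$.

The test $A_0$ reads $a^0,\dots,a^5$ from $V_0,\dots,V_5$. Let $\xi\in[0,2^{5N})$ be the integer whose $j$th most significant digit in base $32$ has bits $a^1_j+a^0_j,\dots,a^5_j+a^0_j$. In the last four blocks, $A_0$ prescribes sign cuts if $\xi<I$, the $i$th quadruple if $\xi=I+i-1$ with $i\in[m]$, and empty bicliques otherwise. Taking $\mu_0,\dots,\mu_5$ uniform and the other measures from Lemma~\ref{lem:quad} proves (1).

For (2), let $\varepsilon_j$ be the maximum of $|\E_{\mu_b}\chi_y|$ over $b\le5$ and nonzero $y$ supported on $\{0,\dots,j\}$. For $a\in\F_2^j$, write the $\nu_b$-measure of the strings beginning with $a$ as $2^{-j}(1+\eta_b(a))$. Fourier inversion gives $|\eta_b(a)|\le2^{j+2}\varepsilon_j$. The tests that read nothing give $\varepsilon_1^2\le\Delta$. In particular, the mean of $\eta_b$ on $\F_2^j$, which is $-(\E_{\mu_b}(-1)^{v_0})^2$, is $O(\Delta)$.

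We claim that if $j\in[N]$ and $\Delta\le2^{-4j-4}$, then $\varepsilon_j^2\le4^j\Delta$. This holds for $j=1$. For $j\ge2$, induction gives $\varepsilon_{j-1}\le2^{-j-3}$, so every prefix of length $j-1$ has $\nu_b$-measure at least $2^{-j}$. If the last nonzero coordinate of $y$ is $y_j$, then one of our tests therefore prescribes the cut of $\chi_y$ in $V_b$ on a set of measure at least $4^{-j}$. Hence $\Delta\ge4^{-j}(\E_{\mu_b}\chi_y)^2$, proving the claim.

Let $\omega$ be the image of $\nu_0\times\dots\times\nu_5$ under $\xi$. An \emph{interval of level $j$} is a set $Y$ obtained by fixing the first $j$ digits. For suitable shifts $c_b\in\F_2^j$, and provided $\Delta\le2^{-4j-4}$, we have
\begin{equation}\label{eq:omega}
\omega(Y)=2^{-5j}\,\E_{a\in\F_2^j}\prod_{b=0}^5\big(1+\eta_b(a+c_b)\big)=2^{-5j}+O(2^{-j}\Delta).
\end{equation}
Indeed, the terms linear in the $\eta_b$ have mean $O(\Delta)$, and the claim gives $\eta_b^2\le2^{4j+4}\Delta\le1$.

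Since $\theta_0\le1$, we may assume $\Delta\le2^{-8}$. Let $J\in[N]$ be maximal with $\Delta\le2^{-4J-4}$. If $x\le2^{5N}$ is a multiple of $2^{5(N-J)}$, then $[0,x)$ is a disjoint union of at most $32$ intervals of each level $j\in[J]$. Summing~\eqref{eq:omega} gives $\omega([0,x))=2^{-5N}x+O(\Delta)$. If $J=N$, it follows that
\[
\theta_0\le2^{-5N}I+O(\Delta)+\big(2^{-5N}+O(2^{-N}\Delta)\big)S^*=\rho+O(\Delta).
\]
If $J<N$, then $\Delta>2^{-4J-8}$. Rounding $I+m$ up to a multiple $x$ of $2^{5(N-J)}$, we obtain
\[
\theta_0\le\omega([0,x))\le\rho+2^{-4N}+2^{-5J}+O(\Delta)=\rho+O(\Delta).\qedhere
\]
\end{proof}

It remains to combine the tests so that an optimal weighting cannot ignore any of them.

\begin{proof}[Proof of Proposition~\ref{prop:D}]
Fix an integer $d\ge3$ with $e^d\ge2(60C+1)$, and put $L=\lceil2e^d\rceil$ and $r=(L-1)d+20$. Take disjoint $d$-sets $W_1,\dots,W_L$ outside the blocks. Let $E_i=\bigcup_{j\ne i}W_j$ and $T_i(y)=\prod_{v\in E_i}y_v$. For an integer $h\in[60C,L-1]$ and $\rho\in[0,1]$, set
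\[
\Psi(h+\rho)=\max\Big\{T_1(y)+\dots+T_h(y)+\rho T_{h+1}(y):y\ge0,\ \sum_vy_v=(L-1)d\Big\}.
\]
This defines a continuous function on $[60C,L]$ with $\Psi\ge1$. Uniform weights give $\Psi(L)\ge L(1-1/L)^{(L-1)d}\ge2$.

For algebraic $\rho$, take the tests from Lemma~\ref{lem:tests}. Choose $D_1,\dots,D_h$ from $A_1,\dots,A_{30}$, using each at least $2C$ times, and let $D_{h+1}=A_0$. Let $D$ be the $r$-graph with edges $E_i\cup e$, where $i\le h+1$ and $e\in E(D_i)$. We claim that $\Lambda(D)=\Psi(h+\rho)$.

Lemma~\ref{lem:tests}(1) gives the lower bound. For the upper bound, we may suppose $\Lambda(D)>1$. Let $x$ be optimal and let $\pi_i$ be the proportion of $p_D(x)$ coming from edges containing $E_i$, so that $\pi_i=0$ for $i>h+1$. By Lemma~\ref{lem:basic}(3), each block has total weight $2$ and $x_v=1-\pi_i$ for $v\in W_i$. Since tests have value at most $1$,
\[
\pi_i\Lambda(D)\le T_i(x)=\prod_{j\ne i}(1-\pi_j)^d\le e^{-d(1-\pi_i)}.
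\]
The concave function $\log u+d(1-u)$ is nonnegative at $u=2e^{-d}$ and at $u=1$. As $\Lambda(D)>1$, it follows that $\pi_i<2e^{-d}$ for every $i$. Hence $T_i/T_j\ge(1-2e^{-d})^d\ge1/2$ for all $i$ and $j$. Lemma~\ref{lem:tests}(2) now gives
\[
\Lambda(D)\le\sum_{i\le h}T_i-2C\Delta\min_iT_i+(\rho+C\Delta)T_{h+1}\le\Psi(h+\rho),
\]
as claimed.

When $h=60C$, the bounds $\pi_i<2e^{-d}$ contradict $\sum_{i\le h+1}\pi_i=1$. Thus $\Psi(60C)=1$. So the equation $\Psi(z)=\beta$ has a solution, and its least solution is algebraic by the Tarski--Seidenberg theorem. This gives $D$ with $\Lambda(D)=\beta$.

To see that $D$ is decodable, consider an $r\times k$ matrix, with $k>r$, all of whose transversals are edges. Changing one entry of a transversal cannot change the set $E_i$ it contains. So $i$ is the same for all transversals, each vertex of $E_i$ fills a row, and each block contains two entire rows. Number the columns from $0$. Let $\mathrm{dec}$ return the entry in column $b$ for a row lying in $V_b$, and the entry in column $0$ for any other row.

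We show by induction on $b=0,\dots,10$ that an edge of $D_i$ results if the two rows in $V_{b'}$ both use column $b'$ for each $b'<b$, while the rows in the remaining blocks use any distinct columns numbered at least $b$. The case $b=0$ is our assumption. For the step from $b$ to $b+1$, fix the choices outside $V_b$. By the definition of a test, the pairs in $V_b$ completing them to an edge of $D_i$ form a biclique, whether or not $V_b$ is read. Let $u$ and $u'$ be the rows in $V_b$ and let $j,j'>b$ be two unused columns. By induction, $u_b,u'_j,u_{j'},u'_b$ is a walk in this biclique. It has length three, so $u_bu'_b$ is an edge of the biclique. The case $b=10$ is the required property.
\end{proof}

\subsection{Part II}
Fix $r$ from Proposition~\ref{prop:D} and let $k$ be large. Suppose that $\alpha\le k^{-7}$ and put $\beta=\alpha k^k/k!\ge1$. Following~\cite{GS}, we enlarge the interval $[1,2]$ by joining with hypergraphs that are built one edge at a time.

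Greedily choose a $(k-r)$-graph $G_0$ on $k^2$ vertices in which distinct edges $e,e'$ satisfy $|e\setminus e'|\ge3$. Each edge excludes at most $k^6$ sets, so we obtain at least a $k^{-6}$ proportion of all $(k-r)$-sets. Uniform weights give
\[
\Lambda(G_0)\ge\frac1{2k^6}\cdot\frac{(k-r)^{k-r}}{(k-r)!}\ge\frac{e^{-r}}{2k^6}\cdot\frac{k^k}{k!}\ge\beta.
\]
Adding an edge increases $\Lambda$ by at most $1$, so some subgraph $K\subseteq G_0$ satisfies $1\le\Lambda(K)\le\beta\le2\Lambda(K)$. Choose a decodable $r$-graph $D$ with $\Lambda(D)=\beta/\Lambda(K)$ and put $H=D*K$. Then $\lambda(H)=\alpha$.

By Lemma~\ref{lem:product} and induction on the number of factors, it suffices to show that $G\times G'\to H$ implies $G\to H$ or $G'\to H$. Passing to components, we may assume that $G$ and $G'$ are connected and have edges. Let $\varphi\colon G\times G'\to H$ be a homomorphism.

For $e\in E(G)$ and $f\in E(G')$, all transversals of the matrix $(\varphi(u,y))_{u\in e,y\in f}$ are edges of $H$. A swap changes at most two entries, so all transversals contain the same edge of $K$. By Lemma~\ref{lem:matrix}, each vertex of this edge occupies exactly a row or exactly a column. These $k-r$ lines are disjoint, so they are all rows or all columns, and the other entries lie in $V(D)$. In the first case, every column and no row meets both $V(D)$ and $V(K)$. In the second case, the reverse holds. Two such matrices sharing a row or a column are therefore in the same case.

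By connectedness and symmetry, we may assume that the first case always occurs. Fix an edge $f$ of $G'$ and an order on it. Send $u\in V(G)$ to the common value of the row $(\varphi(u,y))_{y\in f}$ if this row lies in $V(K)$, and to its image under $\mathrm{dec}$ if it lies in $V(D)$. This is a homomorphism $G\to H$, as required.

\subsection{Part III}
Suppose now that $\alpha\ge k^{-7}$, and put $s=r+1$. Let $q\ge q_0=\lceil k^{3/2}\rceil$. Let $\mathcal S$ be a possibly empty initial segment of the lexicographic order on the $s$-subsets of $[q]$, all of whose members contain $1$. Below, $o(1)$ refers to $k\to\infty$ and is uniform in all other parameters.

We call the elements of $[q]$ \emph{roots}, and call a set of roots \emph{allowed} if it contains no member of $\mathcal S$. For an $r$-graph $D$ on a set $X$ disjoint from $[q]$, let $H(q,\mathcal S,D)$ consist of the $k$-sets $e\subseteq[q]\cup X$ such that $e\cap[q]$ is allowed and $e\cap X$ is either an edge of $D$ or has size at most $1$. Then $\Lambda(H(q,\mathcal S,D))=\Phi_{q,\mathcal S}(\Lambda(D))$, where
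\[
\Phi_{q,\mathcal S}(z)=\max\Big\{P_k(x)+wP_{k-1}(x)+z(w/r)^rP_{k-r}(x):x,w\ge0,\ w+\sum_{a\in[q]}x_a=k\Big\}
\]
and $P_j(x)$ is the sum of $\prod_{a\in A}x_a$ over the allowed $j$-sets $A$. The roots $2,\dots,q$ and one vertex of $X$ span a clique, so $\Phi_{q,\mathcal S}\ge\kappa_q$, where $\kappa_q=\binom qk(k/q)^k$.

\begin{lemma}\label{lem:range}
There are $q$, $\mathcal S$ and a decodable $r$-graph $D$ with $\lambda(H(q,\mathcal S,D))=\alpha$.
\end{lemma}

\begin{proof}
Take a maximiser $(x,w)$ for $\Phi_{q,\mathcal S}(1)$ with $w$ as large as possible. For a root $a$, write $P_j=A_j+x_aB_{j-1}$, where the $A_j$ and $B_j$ do not involve $x_a$ and $B_j\le A_j$. The objective is
\[
A_k+(x_aB_{k-1}+wA_{k-1})+wx_aB_{k-2}+r^{-r}(w^rA_{k-r}+w^rx_aB_{k-r-1}).
\]
If $x_a>w$, exchanging $x_a$ and $w$ would not decrease it. Hence $x_a\le w$ for all $a$.

For $0\le j\le r+s$, Maclaurin's inequality bounds the elementary symmetric polynomial of degree $k-j$ in $x$, and hence $P_{k-j}(x)$, by
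\begin{equation}\label{eq:mac}
\binom q{k-j}\Big(\frac{k-w}q\Big)^{k-j}\le(1+o(1))e^{-(1-o(1))w}\kappa_q.
\end{equation}
It follows that $1\le(1+o(1))e^{-(1-o(1))w}(1+w+(w/r)^r)$. This bounds $w$, and since $1+w+(w/r)^r<e^w$ for $w>0$, it forces $w=o(1)$. So both $\Phi_{q,\mathcal S}(1)$ and $P_k(x)$ are $(1+o(1))\kappa_q$. Subsets of allowed sets are allowed, so $jP_j\le kP_{j-1}$, and therefore $P_{k-r}(x)\ge(1-o(1))\kappa_q$.

Let $\mathcal S'$ be obtained by adding the next set to $\mathcal S$. At the point $(x,w)$, raising $z$ from $1$ to $2$ gains at least $(1-o(1))(w/r)^r\kappa_q$. Replacing $\mathcal S$ by $\mathcal S'$ then loses $O(w^s\kappa_q)$, by~\eqref{eq:mac} and the bound $x_a\le w$. As $s>r$ and $w=o(1)$, we get
\[
\Phi_{q,\mathcal S'}(1)\le\Phi_{q,\mathcal S}(1)\le\Phi_{q,\mathcal S'}(2).
\]
When $\mathcal S$ consists of all $s$-sets containing $1$, that root is isolated and $\Phi_{q,\mathcal S}=\Phi_{q-1,\emptyset}$.

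The union of all the intervals $\Phi_{q,\mathcal S}([1,2])$ is thus an interval. Its supremum is $k^k/k!$, and it contains $\Phi_{q_0,\emptyset}(1)\le2\kappa_{q_0}\le2e^{-\sqrt k/3}k^k/k!$. So it contains $\alpha k^k/k!$. For suitable $q$ and $\mathcal S$, the least $z\in[1,2]$ with $\Phi_{q,\mathcal S}(z)=\alpha k^k/k!$ exists and is algebraic. Proposition~\ref{prop:D} supplies $D$.
\end{proof}

Let $H=H(q,\mathcal S,D)$ be given by this lemma. Put $t=\lceil\sqrt k\rceil$ and let $n$ be the largest multiple of $t$ not exceeding $(q-k)\binom{k-t}2/\binom k2$. Then $n=(1-o(1))q$.

Every $k$-graph $G$ with $\Lambda(G)\ge\kappa_q$ has $n/t$ disjoint faces of size $t$. Indeed, let $A$ be the union of a maximal family of such faces. Every edge has more than $k-t$ vertices in $A$. So, if $k$ independent samples form an edge, the first $k-t$ of them that land in $A$ are distinct. By Maclaurin's inequality,
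\[
\exp\Big(-\tbinom{k-t}2\big/|A|\Big)\ge\lambda(G)\ge\prod_{i<k}(1-i/q)\ge\exp\Big(-\tbinom k2\big/(q-k)\Big),
\]
whence $|A|\ge n$.

In the proof of Lemma~\ref{lem:product}, we may include these $n/t$ faces in $U$ and keep an edge through each of them. We obtain a complete list $(G_1,U_1),\dots,(G_M,U_M)$ in which each $U_i$ contains a copy of $[n]$ partitioned into faces of size $t$. Repeating a witness if necessary, assume $M\ge2$. Let $F=G_1\times\dots\times G_M$. By Lemma~\ref{lem:product}, it remains to rule out a homomorphism $\varphi\colon F\to H$. Suppose there is one. We first single out one factor, an idea familiar from colourings of powers of cliques~\cite{GL,BG}.

\begin{lemma}\label{lem:dictator}
After reordering the factors, there is a face $B$ of $G_2\times\dots\times G_M$, with $|B|\ge t/2$, such that each root belongs to $\varphi(\{u\}\times B)$ for at most one $u\in U_1$.
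\end{lemma}

\begin{proof}
A product of $M$ faces of size $t$ can be identified with $(\Z/t\Z)^M$, and the cosets of the diagonal are faces. So $[n]^M$, and likewise $[n]^{M-1}$, is partitioned into faces of size $t$. At most $r$ points of a face are mapped into $X$. Adjacent points form a face, so the sets $I_a=\varphi^{-1}(a)\cap[n]^M$, for $a\in[q]$, are independent. Moreover,
\[
\sum_{a\in[q]}\big(1/n-\sigma(I_a)\big)\le q/n-1+r/t=o(1).
\]
By Theorem~\ref{thm:GH}, all but $o(n)$ of the sets $I_a$ differ from a slice in measure $o(1/n)$. These slices are distinct, as the $I_a$ are disjoint, and their union has measure $1-o(1)$. If $n_i$ of them are in coordinate $i$, then $\prod_i(1-n_i/n)=o(1)$ and $\sum_in_i\le(1+o(1))n$. If all $n_i\le(1-c)n$, the product is at least $e^{-(1+o(1))/c}$. We may therefore assume that $n_1=(1-o(1))n$.

Let $R_a$ be the set of $y\in[n]^{M-1}$ such that $\varphi(u,y)=a$ for at least two $u\in U_1$. If $y\in R_a$ and $y'$ is adjacent to $y$, then $\varphi(u',y')\ne a$ for every $u'\in U_1$. Indeed, some $u\ne u'$ in $U_1$ has $\varphi(u,y)=a$, and $\{(u,y),(u',y')\}$ is a face. In particular, $R_a$ is independent, so $\sigma(R_a)\le1/n$.

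For each of the $n_1$ roots whose slice is in the first coordinate, there is $v\in U_1$ such that $\varphi(v,y')=a$ for at least half of all $y'$. For these roots,~\eqref{eq:mixing} gives $\sigma(R_a)\le2/(n-1)^2$. There are only $o(n)$ other roots, so $\bigcup_aR_a$ has measure $o(1)$. Some face in the partition of $[n]^{M-1}$ thus has at least $t/2$ points outside this union. Let $B$ be the set of these points. Suppose that $\varphi(u,y)=\varphi(u',y')$ is a root, where $u\ne u'$ lie in $U_1$ and $y,y'\in B$. The choice of $B$ excludes $y=y'$, and if $y\ne y'$ then the two points form a face, which is also impossible.
\end{proof}

Extend $B$ to an edge $f$ of $G_2\times\dots\times G_M$ and fix an order on $f$. The \emph{row} of $u\in V(G_1)$ is $(\varphi(u,y))_{y\in f}$. If at least $s$ of its entries in the columns $B$ are roots, let $\psi(u)$ be the $s$th smallest of these entries, counted with multiplicity. Otherwise, let $\psi(u)$ be the image of the row under $\mathrm{dec}$ if the row lies in $X$, and any vertex of $X$ if it does not. Note that if $\psi(u)\in X$, then more than $t/2-s>r$ entries of the row lie in $X$.

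Suppose that an edge $e$ of $G_1$ has at least two vertices mapped into $X$ by $\psi$. Then some transversal of the matrix formed by its rows has at least two entries in $X$. Every transversal has $0$, $1$ or $r$ such entries, and a swap changes this number by at most two. As $r\ge4$, every transversal has exactly $r$. Apply Lemma~\ref{lem:matrix} to the indicator of $X$. If all rows of the indicator were equal, each would have exactly $r$ ones, which is false. So exactly $r$ rows lie in $X$ and the others consist of roots. Thus $\psi$ maps $r$ vertices of $e$ onto an edge of $D$ and the others to roots. Since all pairs in $U_1$ are faces, this and Lemma~\ref{lem:dictator} show that $\psi$ is injective on $U_1$.

Finally, suppose that $u_1,\dots,u_s$ lie in an edge of $G_1$ and $\{\psi(u_1),\dots,\psi(u_s)\}\in\mathcal S$. We can greedily choose distinct $y_1,\dots,y_s\in B$ such that $\varphi(u_i,y_i)$ is a root not exceeding $\psi(u_i)$. The points $(u_i,y_i)$ form a face of $F$, so these roots are distinct and form a face of $H$. But this face is lexicographically no later than a member of $\mathcal S$, so it belongs to $\mathcal S$, a contradiction.

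Hence $\psi$ is an injective homomorphism from $G_1[U_1]$ to $H$, which is impossible for a witness. So $F\not\to H$, and Theorem~\ref{thm:main} is proved.\qed

\section{Proof of Theorem~\ref{thm:ladder}}

Put $g=\log k-\log\log k$. Let $\Gamma$ be a Gumbel random variable, so that $\Prob(\Gamma\le y)=\exp(-e^{-y})$ and $\E\Gamma=\gamma$. We bound $\alpha^{(k)}$ from below in Part I and from above in Part II.

\subsection{Part I}
We delete $k$-sets according to a modular sum, as in~\cite{FR85,BFMP}, but let the modulus depend on the set.

Let $|V|$ be a large multiple of $(k+1)!$. For each $q\in[k+1]$, partition $V$ into equal \emph{cells} $B_{q,1},\dots,B_{q,q}$, so that $B_{q,i}\subseteq B_{q-1,i}$ for $i<q$. Order all cells lexicographically by $(q,i)$. The \emph{type} of a set of at most $k$ vertices is the first cell that it misses.

Fix a cell $B_{q,i}$ with $q\ge3$. The cells $B_{q,j}$ with $j<i$ and $B_{q-1,j}$ with $i<j<q$ precede it, and are disjoint from it and from each other. There are at least $q-2$ of them. Label $q-2$ of them as $C_j$, with $j\in\Z/(q-2)\Z$, and choose $h\colon V\to\Z/(q-2)\Z$ with $h=j$ on $C_j$. For some residue $z$, at most a $1/(q-2)$ proportion of the $k$-sets $e$ of type $B_{q,i}$ satisfy $\sum_{v\in e}h(v)=z$. Form $H$ from the complete $k$-graph on $V$ by deleting these sets, for every such cell, and also all sets with at most one vertex in $B_{2,1}$ or at most one vertex in $B_{2,2}$.

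A face $S$ of size $k-1$ meets both $B_{2,1}$ and $B_{2,2}$, so it has type $B_{q,i}$ for some $q\ge3$. With the notation for this cell, let $j=z-\sum_{v\in S}h(v)$. For every $v\in C_j\setminus S$, the set $S\cup\{v\}$ has the same type as $S$ and was deleted. A set following $S$ in a ladder must therefore miss $C_j$, and so has an earlier type. Hence $H$ is $L^{(k)}_\ell$-free for $\ell>(k+1)^2$.

Let $Q$ be the largest $q$ such that $k$ independent uniform points meet all of $B_{q,1},\dots,B_{q,q}$. As the cells are nested, the first missed cell belongs to the partition with $Q+1$ parts, and $\Prob(Q\ge q)$ is the probability that $k$ random balls occupy all of $q$ boxes. In particular, $\Prob(Q<q)\le qe^{-k/q}$. This gives $\Prob(Q<k^{2/3})=o(1/k)$ and $\Prob(k/Q>g+y)=O(e^{-y})$ for $0\le y\le k^{1/3}$.

For fixed $y$ and $q=\lceil k/(g+y)\rceil$, we have $qe^{-k/q}\to e^{-y}$. By the coupon collector theorem~\cite{ER}, the probability of occupying all boxes then tends to $\exp(-e^{-y})$. So $k/Q-g$ converges to $\Gamma$ in distribution, and the tail bounds yield $\E(k/Q)\le g+\gamma+o(1)$. If $Q\ge k^{2/3}$, then $k/(Q-1)=k/Q+o(1)$. Letting $|V|\to\infty$, we conclude that
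\[
k(1-\alpha^{(k)})\le\E(k/Q)+o(1)\le g+\gamma+o(1).
\]

\subsection{Part II}
The next lemma says that an evenly spread family of sets is essentially no easier to hit than a partition.

\begin{lemma}\label{lem:hit}
Let $\mu$ be a probability measure on a finite set $V$ and let $\sigma$ be a measure on a finite set $\Omega$. For $\omega\in\Omega$, let $B_\omega\subseteq V$ have measure $\beta_\omega\le2k^{-3/4}$. Suppose that $c>0$ and $\sigma(\{\omega:v\in B_\omega\})\le c$ for every $v\in V$. Then $k$ independent samples from $\mu$ meet every $B_\omega$ with probability at most
\[
\exp\Big(-\frac{1-o(1)}c\int_\Omega e^{-k\beta_\omega}\,d\sigma\Big),
\]
where $o(1)$ depends only on $k$.
\end{lemma}

\begin{proof}
Define functions on $\Omega$ by $a_0=\frac14\log k$ and $a_{i+1}=a_i-z_i$, where $z_i=\beta(e^{a_i}-1)$. Put $p_i=1-e^{-a_i}$. If $0\le a_i\le a_0$, then $0\le z_i\le2k^{-1/2}$ and
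\[
p_{i+1}=1-(1-p_i)e^{z_i}\ge p_i-(1-p_i)(z_i+z_i^2)=p_i\big(1-\beta(1+z_i)\big).
\]
So all $a_i$ stay in $[0,a_0]$, and $a_k\ge p_k\ge(1-o(1))e^{-k\beta}$.

It suffices to show that, for every $R\subseteq\Omega$, the probability that $i$ samples meet all $B_\omega$ with $\omega\in R$ is at most $\exp(-c^{-1}\int_Ra_i)$. This is clear for $i=0$. For the induction step, let $v$ be the first sample and $R_v=\{\omega\in R:v\in B_\omega\}$. Since $\sigma(R_v)\le c$, Jensen's inequality gives
\[
\E_v\exp\Big(\frac1c\int_{R_v}a_i\Big)\le1+\E_v\frac1c\int_{R_v}(e^{a_i}-1)\le\exp\Big(\frac1c\int_Rz_i\Big).
\]
Combining this with the induction hypothesis for $R\setminus R_v$ completes the step.
\end{proof}

Let $H$ be a $k$-graph on $V$ with $L^{(k)}_\ell\not\to H$ for some $\ell$. All random vertices below are drawn independently from a distribution $\mu$ attaining $\lambda(H)$. By Lemma~\ref{lem:basic}(5), we need to show that $k(1-\lambda(H))\ge g+\gamma-o(1)$, uniformly in $H$ and $\ell$.

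For $S\in V^{k-1}$, let $B(S)$ be the set of $v$ for which $(S,v)$ does not form an edge. Draw an arrow from $S$ to $T\in V^{k-1}$ if no entry of $T$ lies in $B(S)$. A walk with $\ell$ arrows would give a homomorphism from $L^{(k)}_\ell$. So the length $\mathrm{rk}(S)$ of a longest walk starting at $S$ is finite, and it strictly decreases along arrows.

Put $m=\lceil\sqrt k\rceil$ and $b=k^{-3/4}$. For $Z\in V^{k-m}$ and a random $Y\in V^{m-1}$, let $\delta_Z=\E_Y\mu(B(Z,Y))$. Thus $\E_Z\delta_Z=1-\lambda(H)$. Let $\rho(Z)$ be the least integer with $\Prob_Y(\mathrm{rk}(Z,Y)>\rho(Z))\le mb$, and set
\[
\Omega_Z=\{Y:\mathrm{rk}(Z,Y)\le\rho(Z),\ \mu(B(Z,Y))\le b\}.
\]
Let $h(Z)$ be the probability that a random $Z'\in V^{k-m}$ meets $B(Z,Y)$ for every $Y\in\Omega_Z$.

If $Z'$ misses one of these sets, then so does $(Z',Y')$ with probability at least $1-mb$ over $Y'$, and hence $\rho(Z')<\rho(Z)$. Therefore $h(Z)\ge\Prob_{Z'}(\rho(Z')\ge\rho(Z))$. Applying this to a $Z$ with least $\rho(Z)$ among those with $h(Z)\le u$, we obtain
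\begin{equation}\label{eq:unif}
\Prob_Z(h(Z)\le u)\le u\qquad\text{for all }u\ge0.
\end{equation}
We claim that, uniformly for $1\le x\le\log k$,
\begin{equation}\label{eq:h}
k\delta_Z\le x\quad\Longrightarrow\quad h(Z)\le\exp\big(-(1-o(1))ke^{-x}/x\big)+k^{-1/20}.
\end{equation}

To prove this, let $f(v)=\Prob_Y(v\in B(Z,Y))$. Condition $m$ random vertices on not forming an edge with $Z$. The resulting distribution has relative entropy $\log(1/\delta_Z)$ with respect to $\mu^m$, and by symmetry each marginal has density $f/\delta_Z$. Superadditivity of relative entropy and Pinsker's inequality give
\[
\E|f-\delta_Z|\le\delta_Z\sqrt{2\log(1/\delta_Z)/m}\le k^{-5/4+o(1)}.
\]
Put $c=x/k+k^{-11/10}$ and $W=\{v:f(v)>c\}$. Then $\mu(W)\le k^{-3/20+o(1)}$ and $\int_Wf\,d\mu\le k^{-23/20+o(1)}$.

Reveal the positions and values of the entries of $Z'$ that lie in $W$. Let $\Omega$ consist of those $Y\in\Omega_Z$ for which $B(Z,Y)$ contains none of these entries. The expected measure of $\Omega_Z\setminus\Omega$ is at most $k^{-3/20+o(1)}$, while $\Omega_Z$ has measure at least $1-mb-\delta_Z/b$. So, with probability at least $1-k^{-1/20}$, the set $\Omega$ has measure at least $1-2k^{-1/20}$. Suppose this happens.

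The remaining entries of $Z'$ are at most $k$ independent samples from $\mu$ conditioned on $V\setminus W$. For $Y\in\Omega$, the conditional measure $\beta_Y$ of $B(Z,Y)$ is at most $2b$, and its mean over $\Omega$ is at most $(x+o(1))/k$. Jensen's inequality gives $\int_\Omega e^{-k\beta_Y}\ge(1-o(1))e^{-x}$. Since $f\le c=(1+o(1))x/k$ on $V\setminus W$, Lemma~\ref{lem:hit} now proves~\eqref{eq:h}.

Fix a constant $C$. If $x=g+y\in[1,g+C]$ and $k$ is large, then $x\le\log k$ and $ke^{-x}/x\ge e^{-y}$. By~\eqref{eq:unif} and~\eqref{eq:h},
\[
\Prob(k\delta_Z\le x)\le\exp\big(-(1-o(1))e^{-y}\big)+k^{-1/20}.
\]
In particular, this probability is $o(1)$ for $x\le1$. Integrating, we find that
\begin{align*}
k(1-\lambda(H))&\ge\int_0^{g+C}\Prob(k\delta_Z>x)\,dx\\
&\ge g+C-\int_{-\infty}^C\exp(-e^{-y})\,dy-o(1)=g+\E\min(\Gamma,C)-o(1).
\end{align*}
As $\E\min(\Gamma,C)\to\gamma$ when $C\to\infty$, this completes the proof of Theorem~\ref{thm:ladder}.\qed

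\end{document}
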